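\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\DD{\mathcal D}
\def\Ab{\mathcal A}\def\Zb{\mathcal Z}\def\WW{\mathcal W}
\def\x{\mathsf x}\def\y{\mathsf y}\def\te{\vartheta}\def\vs{\varsigma}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Crit}{Crit}\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Inv}{Inv}\DeclareMathOperator{\ch}{ch}

\title[Four kinds of 5-branes]{Bow varieties with four kinds of 5-branes: 3d mirror symmetry in every brane order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Botta and Rim\'anyi proved 3d mirror symmetry for the elliptic stable envelopes of type A bow varieties. We extend their theorem to all diagrams of even and odd NS5 and D5 branes, placed in any order on a line or a circle. The spaces involved are in general not symplectic, and they carry a potential. Branes of opposite parity admit no Hanany--Witten isomorphism. We replace it by analytic continuation in the number of D3 branes.
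\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A type A bow variety is assembled from NS5 and D5 branes. Botta and Rim\'anyi \cite{BR} proved that exchanging the two kinds of branes exchanges the equivariant and K\"ahler variables of the elliptic stable envelopes. Each kind has an odd partner, brought into this geometry by Rim\'anyi and Rozansky \cite{RR}. We prove mirror symmetry for every diagram made of these four kinds of 5-branes.

The main difficulty is the order of the branes. An NS5 and a D5 brane of equal parity pass through each other by a Hanany--Witten isomorphism. For opposite parities the two orders give different families of spaces. We show that their stable envelopes are nevertheless values of one meromorphic function.

\subsection{Stable envelopes}
Elliptic stable envelopes were introduced in \cite{AO} and constructed inductively in \cite{O}. They were extended to certain non-symplectic varieties in \cite{IMZ}. For varieties with a potential, the cohomological and K-theoretic versions are constructed in \cite{COZZ}, after higher spin examples in \cite{BZ,YZ}.

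A brane diagram $\DD$ determines a smooth variety $X$ with a function $W$ and an action of a torus $A\times\C^\times$. The $A$-fixed critical points of $W$ form vector spaces $F_f$, indexed by tie diagrams $f$. We use Okounkov's construction with coefficients in vanishing cycles, and study the matrix
\[
S_{fg}(a,z,h)=\Stab(f)|_g\,\big/\,\Stab(g)|_g .
\]
Here $a$ and $z$ are the equivariant and K\"ahler variables, and $h$ belongs to $\C^\times$. All variables are written additively.

\subsection{3d mirror symmetry}
Mirror symmetry of this matrix was proved for cotangent bundles of Grassmannians and full flag varieties in \cite{RSVZ1,RSVZ2}, for Langlands dual flag varieties in \cite{RW2}, and for linear diagrams of even branes in \cite{BR}. For the last class, \cite{BD} proves the corresponding statement about vertex functions. The Hilbert scheme of the plane comes from a circular diagram, and its self-duality is stated as a conjecture in \cite{S}. Odd branes correspond to the rotated branes of $\mathcal N=2$ theories, whose mirror symmetry is predicted in \cite{BHOY,AKLM}.

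\subsection{Four kinds of branes and the Main Theorem}
The mirror diagram $\DD^!$ is obtained by exchanging NS5 and D5 branes, keeping parities and dimensions. It has the same tie diagrams as $\DD$. Let $\te(F_f)$ be the elliptic Euler class of $F_f$.

\medskip
\noindent{\bf Main Theorem} (Theorem \ref{main}). {\em For every brane diagram $\DD$, linear or circular, with any parities and any order of the branes, there are signs $\varepsilon(f)$ such that}
\[
\te(F_f)\,S^{\DD}_{fg}(a,z,h)=\varepsilon(f)\varepsilon(g)\,\te(F_g)\,S^{\DD^!}_{gf}(z,a,-h).
\]

If all branes are even, the model is equivalent to a bow variety and each $F_f$ is a point. For a line this is the theorem of \cite{BR}, with variables translated by multiples of $h/2$. For a circle it covers affine type A.

Here are two examples with odd branes.
\begin{itemize}
\item Put $n$ even D5 branes between two odd NS5 branes on a line, with all inner dimensions $d$. The model is a vector bundle over the Quot scheme of length $d$ quotients of $\mathcal O_{\mathbb A^1}^n$, with $W=0$. The tie diagrams of its mirror index the zero weight space of $S^d\C^n\otimes(S^d\C^n)^*$.
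\item Put one even NS5 and one odd D5 brane on a circle, with both dimensions $d$. The model has three matrices and the potential $\tr B[C,D]-JDCI$. Its tie diagrams are the plane partitions of size $d$ lying in the union of two coordinate planes. The theorem makes this model self-dual.
\end{itemize}

\subsection{Our proof}
We move all D5 branes far to the right. When a D5 brane meets an NS5 brane of opposite parity, we place one on top of the other. This configuration is known in physics as flavor doubling \cite{BH}. It has an extra equivariant parameter $\nu$. One order of the branes is found at $\nu=0$, and infinitely many diagrams with the other order are found at multiples of $h$. So mirror symmetry for the latter implies it for the former. Dualities with a complex highest weight appear, for hypergeometric integrals, in \cite{TV}.

After finitely many steps all ties point the same way. We then resolve the 5-branes into branes of charge one, following the strategy of \cite{BR}. Each entry of $S$ becomes a single entry of a matrix indexed by affine permutations. For that matrix we use the recursion of Rim\'anyi and Weber \cite{RW1,RW2}; see also \cite{LZZ}.

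\section{Brane diagrams, models, fixed points}

\subsection{Brane diagrams}
A diagram $\DD$ is a circle carrying $m\ge1$ NS5 branes and $n\ge1$ D5 branes, with a vector space on each segment. Each brane has a parity, $+1$ (even) or $-1$ (odd). Linear diagrams are those with a zero segment.

We unroll the circle. The NS5 branes $\Zb_i$ and D5 branes $\Ab_j$ are numbered by $\Z$ from left to right. They have parities $\epsilon_i,\eta_j$ and variables $z_i,a_j$, with
\[
z_{i+m}=z_i+\zeta,\qquad a_{j+n}=a_j+t .
\]
Sums and products over branes run over one period. Let $A$ be the torus with characters $a_1,\dots,a_n,t$, and $T=A\times\C^\times_h$. Translation by a period twists every space by $t$. We pass to finite covers of the factors other than $A$ when fractional weights occur.

\subsection{The model}
Each brane carries linear data, which determine endomorphisms $B^-,B^+$ of the spaces $V^-,V^+$ on its left and right.

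At $\Zb_i$ the data are $C:V^+\to V^-$ and $D:V^-\to V^+$, both of weight $\epsilon_ih/2$. We put $B^-=CD$ and $B^+=DC$.

At $\Ab_j$ let $V'$ be the larger and $V$ the smaller adjacent space, and $k=\dim V'-\dim V$. The data are an isomorphism $V'\cong\C^k\oplus V$, together with $B\in\End V$, $I\in V$, $J\in V^*$ and $\mathsf m\in\C^k$. The endomorphism of $V'$ has the \emph{hook form}
\begin{equation}\label{hook}
B'e_s=e_{s+1}\ (s<k),\qquad B'e_k=\mathsf m+I,\qquad B'y=By+J(y)e_1\ (y\in V).
\end{equation}
If $k=0$ we put $B'=B+IJ$. This is the Hurtubise normal form of a three-way part \cite[Prop.~3.2]{NT}. The maps $B,B'$ have weight $\eta_jh$, and $e_s$ has weight $\gamma_s=a_j+(\frac{k+1}2-s)\eta_jh$. Thus $I$ is twisted by $-\gamma_{k+1}$ and $J$ by $\gamma_0$, also when $k=0$.

Put an endomorphism $\x$ of weight $h$ on each segment, and give each even brane two multipliers $\y^\pm\in\End V^\pm$ of weight $-h$. On the smooth affine variety $\mathbb M$ of all these data define
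\[
W=\sum_{\rm even}\Big(\tr\y^-(B^--\x^-)-\tr\y^+(B^+-\x^+)\Big)+\sum_{\rm odd}\Big(\tr\x^+B^+-\tr\x^-B^-\Big).
\]

A \emph{subrepresentation} is a family of subspaces preserved by all maps, containing all vectors $I$, and of the form $\C^k\oplus V_\circ,\ V_\circ$ at each D5 brane. A point is \emph{stable} if it has no proper subrepresentation. Let $V_i$ be any space between $\Zb_i$ and $\Zb_{i+1}$. By the Hilbert--Mumford criterion, stability is semistability for $\theta=\bigotimes\det V_i$. Stable points have trivial stabilizer in the product of the general linear groups of the segments. Their quotient $X(\DD)$ is therefore smooth and projective over an affine variety.

\subsection{Reductions}
Suppose that near its critical locus a space is open in a vector bundle $U^*$, and $W=W_1+\langle\lambda,\psi\rangle$. Here $\lambda$ is the fiber coordinate, $W_1$ is a function on the base, and $\psi$ is an equivariant section of $U$ transversal to zero. The \emph{reduction} is $(\psi^{-1}(0),W_1)$. It has the same critical scheme. Models linked by reductions are \emph{equivalent}. A reduction of $\mathbb M$ gives one of $X$, since it identifies the affine critical schemes and hence their semistable points.

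Let $B_l,B_r$ be the endomorphisms of a segment defined by its two branes, and let $\epsilon$ be the parity of the right brane. After a reduction the segment contributes $\epsilon\tr\phi(B_r-B_l)$, with one free matrix $\phi$, if the parities agree. It contributes $\epsilon\tr B_lB_r$ otherwise. This is the construction of \cite{RR}, for an arbitrary order of the branes. An even diagram reduces further to its bow variety, with $W=0$.

Rescaling the multipliers and the odd branes rescales $W$, so the sign of $W$ is immaterial. Hence, up to equivalence, the model is unchanged by reflecting $\DD$. It is also unchanged by reversing all parities and the sign of $h$.

\begin{lemma}\label{lemhook}
Let $B'$ have the form \eqref{hook} with $k\ge1$. If $\y$ commutes with $B'$ and is trace-orthogonal to the variations of $\mathsf m,I,J$, then $\y\in\End V$.
\end{lemma}

\begin{proof}
Orthogonality means $e_k^*\y=0$ and $\y e_1\in\C^k$. Write $\y e_1=P(B')e_1$ with $\deg P<k$. If $P\ne0$, then $e_k^*\y e_{k-\deg P}\ne0$. So $\y$ kills $\C^k$. Its image is killed by all $e_k^*B'^s$, whose span contains $e_1^*,\dots,e_k^*$.
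\end{proof}

\subsection{Torus fixed points}
A \emph{tie diagram} $f$ is a periodic family of ties, $b_{ij}\ge0$ of them joining $\Zb_i$ to $\Ab_j$, covering each segment as often as its dimension. We require $b_{ij}\le1$ if $\epsilon_i=\eta_j$.

\begin{proposition}\label{fixed}
The scheme $\Crit(W)^A$ is the disjoint union, over tie diagrams, of the vector spaces $F_f=\prod_{\epsilon_i\ne\eta_j}\operatorname{Sym}^{b_{ij}}\C$. The factor $(i,j)$ has weights $s\eta_jh$, $1\le s\le b_{ij}$. The function $W$ vanishes on $F_f$.
\end{proposition}

\begin{proof}
Write $\y^\pm=B^\pm$ for an odd brane. At a critical point the two neighbors of a segment define the same $\y$. At an NS5 brane, $C$ and $D$ intertwine both $\x$ and $\y$. Their products equal $\x$ if the brane is even, and $\y$ if it is odd. At an even D5 brane the two maps $\x$ are $B,B'$. By Lemma \ref{lemhook} the two maps $\y$ are $\y$ and $0\oplus\y$; they commute with $B'$ and kill $I$. At an odd D5 brane $\x$ and $\y$ change roles.

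A stable $A$-fixed point splits into weight spaces. The part of weight $a_j$, which we call a \emph{column}, is a representation of the unrolled diagram in which all D5 branes but $\Ab_j$ act as identities. By symmetry let $\Ab_j$ be even.

The spaces $\C[B]I$ and $\C^k\oplus\C[B]I$, with their images under the maps pointing away from $\Ab_j$, form a subrepresentation killed by $\y$. By stability $\y=0$, the outward maps are onto, and every space is a cyclic module $\C[s]/P$ with $s=\x$.

At $\Ab_j$ the two polynomials satisfy $P'=MP-R$. Here $M$ is monic of degree $k$ and encodes $\mathsf m$, and $R=P\cdot J(s-B)^{-1}I$ encodes $J$. So the D5 data amount to an arbitrary pair of monic polynomials.

At an NS5 brane the outer polynomial divides the inner one. Let $b_{ij}$ be the degree of the quotient. If the brane is odd, the inward map is zero and the quotient is any monic polynomial. If it is even, the inward map is determined, and it exists exactly when the quotient is $1$ or $s$. By Nakayama's lemma this argument works over any local $\C$-algebra.
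\end{proof}

\section{Transitions}

Consider an adjacent pair of an NS5 and a D5 brane. In this section $V_1,V_0,V_2$ are the spaces on their left, between them and on their right, of dimensions $d_1,d_0,d_2$. Let $\DD_K$ be the diagram in which the two branes are exchanged and the middle dimension is $d_1+d_2-d_0+K$. Suppose a tie diagram $f$ has $b_f$ ties between the two branes. When $K-b_f$ is an allowed number of ties, this gives a tie diagram of $\DD_K$, again called $f$.

\subsection{Equal parities}
The following is the Hanany--Witten isomorphism of \cite{NT}.

\begin{proposition}\label{HW}
If the parities agree, then $X(\DD)$ and $X(\DD_1)$ are equivalent.
\end{proposition}

\begin{proof}
By symmetry assume that both branes are even, the NS5 brane is on the left, and $V_0=\C^k\oplus V_2$ with $k\ge1$. The middle multipliers impose $DC=B'$, transversally by Lemma \ref{lemhook}. Then $V_1$ is the direct sum of $\langle Ce_1,\dots,Ce_{k-1}\rangle$ and $V_0'=D^{-1}(\C e_1\oplus V_2)$.

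Let $C':V_2\to V_0'$ and $D':V_0'\to V_2$ be the components of $C$ and $D$. Then $B=D'C'$, and $CD$ has hook form with corner $C'D'$. Its remaining entries are the free data $Ce_k$ and $e_1^*D|_{V_0'}$. This is the reduction of the other order, with the same outer endomorphisms and the prescribed weights. Counting dimensions in each column shows that the ties correspond as stated.
\end{proof}

\subsection{Opposite parities}
Assume that $\Ab_j$ is even and the NS5 brane is odd. Delete both branes and $V_0$. Insert $C:V_2\to V_1$ and $D:V_1\to V_2$ of weight $-h/2$, and $I_p\in V_p$, $J_p\in V_p^*$ for $p=1,2$, with the potential
\[
W_\times=\tr D(C\x_2-\x_1C)+J_1CI_2+J_2DI_1 .
\]
Enlarge $T$ by a character $u$. Twist $I_1$ by $-a_j+\frac h4-\frac u2$ and $I_2$ by $-a_j+\frac h4+\frac u2$. Invariance fixes the weights of the $J_p$. Call the resulting quotient $X_\times$.

For $k\ge-1$, let $X^{p,k}$ be the product of $X_\times$ with the space of polynomials $M$ of degree at most $k$, with the extra term $-J_pM(\x_p)I_p$ in the potential.

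Suppose the NS5 brane of $\DD$ is on the left, and put $k_0=d_0-d_2$. Define
\[
(\widetilde X,\Phi)=\begin{cases}(X^{1,k_0},\ \text{the coefficient of }s^{k_0}\text{ in }M)&k_0\ge0,\\ (X^{2,-k_0-2},\ J_2\x_2^{-k_0-1}I_2)&k_0<0.\end{cases}
\]
In both cases $\Phi$ has weight $\nu=u-(k_0+\frac12)h$. If the NS5 brane is on the right, exchange the indices $1,2$ and replace $u$ by $-u$. Up to signs of variables this leaves $X_\times$ unchanged.

\begin{proposition}\label{cross}\
\begin{enumerate}
\item The slice $\{\Phi=1\}\subset\widetilde X$, with the torus $\nu=0$, is equivalent to $X(\DD)$.
\item For every $X^{p,k}$, the scheme $\Crit(W)^A$ is a disjoint union of vector spaces without zero weights, on which $W=0$.
\item A tie diagram $f$ of $\DD$ gives such a component in $\widetilde X$. It is $F_f$ with the factor $\operatorname{Sym}^{b_f}\C$ replaced by a space with weights $\nu,\nu+h,\dots,\nu+b_fh$, whose first coordinate is $\Phi$. On the other components $\Phi=0$.
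\end{enumerate}
\end{proposition}

\begin{proof}
(1) First eliminate the multipliers of the D5 brane. Let $B'$ be as in \eqref{hook}. Write $\hat C:\C^k\oplus V\to V_1$ as $(c_1,\dots,c_k,C)$, and $\hat D$ as $(\delta_1,\dots,\delta_k,D)$. Then $\tr\hat D(\hat CB'-\x_1\hat C)$ equals
\begin{equation}\label{expand}
\tr D(CB-\x_1C)+JDc_1+\sum_{s<k}\delta_s(c_{s+1}-\x_1c_s)+\delta_k\Big(CI+\sum_s\mathsf m_sc_s-\x_1c_k\Big).
\end{equation}

If $k_0=k\ge1$, this is the potential of the pair in $\DD$. The $\delta_s$ with $s<k$ impose $c_s=\x_1^{s-1}c_1$. With $(I_1,J_1,I_2,J_2)=(c_1,\delta_k,I,J)$ we get $W_\times-J_1M(\x_1)I_1$, where $M$ is monic of degree $k$.

If $k_0=0$, then $J_1$ imposes $I_1=CI_2$ on the slice. This leaves the potential of the pair in $\DD$.

Let $k_0=-k<0$. On the slice, $M$ imposes $J_2\x_2^sI_2=0$ for $s<k-1$. These equations are transversal, as one sees by varying $J_2$. Put $e_s=\x_2^{s-1}I_2$ and $V_0=\bigcap_{s<k}\ker J_2\x_2^s$. Then $V_2=\C^k\oplus V_0$, the map $\x_2$ has hook form, and $J_2=e_k^*$. So $W_\times$ is \eqref{expand} plus $J_1c_1+\delta_kI_1$. The multipliers $J_1,\delta_1,\dots,\delta_{k-1},I_1$ impose $c_s=0$ and $\delta_k=0$. Again the potential of the pair in $\DD$ remains. In all cases the weights agree at $\nu=0$.

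(2), (3) Only the column of $a_j$ differs from Proposition \ref{fixed}. Take $p=1$, the other case being symmetric. The critical equations include
\begin{gather*}
D\x_1-\x_2D=I_2J_1,\qquad DI_1=0,\qquad J_1\x_1^sI_1=0\quad(s\le k),\\
\x_1C-C\x_2=I_1J_2,\qquad CI_2=M(\x_1)I_1 .
\end{gather*}
The remaining ones are $J_1C=0$, $J_2D=J_1M(\x_1)$, $\y_2=DC$ and
\[
\y_1=CD+\sum M_{s+s'+1}\x_1^sI_1J_1\x_1^{s'} .
\]
Hence the spaces $\C[\x_p]I_p$ and their outward images form a subrepresentation. So in this column $V_p=\C[s]/P_p$, where $P_p$ is monic of some degree $l_p$.

Put $R_p=P_p\cdot J_p(s-\x_p)^{-1}I_p$. The first line determines $D$, and is solvable exactly when $P_2\mid R_1$ and $\deg R_1\le l_1-k-2$. The second line determines $C$, and is solvable exactly when $P_1\mid MP_2-R_2$. Solutions thus correspond to the two quotients, which are arbitrary polynomials of degrees at most $l_1-l_2-k-2$ and $l_2-l_1+k$.

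These bounds add up to $-2$. So either $D=J_1=0$ or $C=J_2=M=0$. In both cases the remaining equations hold with $\y=0$, and the rest of the column is as before. The coefficients of the surviving quotient have weights involving $\pm u$. This proves (2).

For $\widetilde X$, the function $\Phi$ is the top coefficient of the quotient of degree at most $l_2-l_1+k_0$. If this number is negative, then $\Phi=0$. Otherwise it equals $b_f$.
\end{proof}

\section{Elliptic stable envelopes}

\subsection{Critical elliptic cohomology}
Let $E=\C/(\Z+\tau\Z)$ and let $\te$ be its odd theta function, with $\te'(0)=1$. For a virtual representation $N=\sum n_s\chi_s$ put $\te(N)=\prod\te(\chi_s)^{n_s}$. This is a meromorphic section of the Thom bundle $\Theta(N)$ on $E_T=\operatorname{Cochar}(T)\otimes E$. Its multipliers depend only on the quadratic form $\ch_2N=\frac12\sum n_s\chi_s^2$, which we call its \emph{type}.

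A \emph{model} is a smooth quasi-projective $X$ with an action of a torus $T\supset A$, an invariant function $W$, bundles $V_1,\dots,V_m$ and a generic cocharacter $\sigma$ of $A$, such that:
\begin{itemize}
\item $\theta=\bigotimes\det V_i$ is ample, and the set $\Lambda$ of points having a limit under $\sigma$ is closed;
\item $TX$ is given as a combination of $V_i\otimes V_{i'}^*$, $V_i$, $V_i^*$ and $1$, twisted by characters, which is self-dual on $A$;
\item the scheme $\Crit(W)^A$ lies in $W^{-1}(0)$ and is a disjoint union of representations $F_f$ without zero weights.
\end{itemize}
The spaces above are models. We write $f$ also for the origin of $F_f$, and $N_f^\pm$ for the attracting and repelling parts of $T_fX$. The \emph{standard chamber} makes $\langle a_j,\sigma\rangle$ increase with $j\in\Z$.

Define a sheaf on $E_T$ by
\[
\mathcal H=\varinjlim\operatorname{Ell}_T\big(O,\ O'\cup\{\operatorname{Re}W<0\}\big).
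\]
Here $O\supset W^{-1}(0)$ and $O'\supset W^{-1}(0)\setminus\Lambda$ are open and invariant under the compact torus. For $p\in E_T$, let $X^p$ be the locus fixed by $\bigcap_{\chi(p)=0}\ker\chi$. By Grojnowski's construction \cite{G},
\[
\mathcal H_p=H^*_{T,\Lambda}(X^p,\varphi_W)\otimes_{H_T^*(\mathrm{pt})}\mathcal O_p ,
\]
where $\varphi_W$ is the complex of vanishing cycles of $W|_{X^p}$. So $\mathcal H$ depends only on a neighborhood of $\Lambda\cap\Crit W$. An ordinary elliptic class with supports in $\Lambda\cap W^{-1}(0)$ defines a section of $\mathcal H$.

The Hessian of $W$ is nondegenerate on $T_gX^A/F_g$. Choose one weight from each pair $\pm\chi$ of nonzero weights there. Call their sum $U_g$, and put $\omega_g=\te(U_g)$. Then
\begin{equation}\label{omega}
\omega_g^2\,\te(F_g)=\pm\te(\text{nonzero weights of }T_gX^A).
\end{equation}

Take a small invariant real disc in $X^A$ through $g$, of maximal dimension, on which $\operatorname{Re}W$ is negative definite. As a representation it is $U_g$ plus a trivial summand. For a section $\gamma$ of $\mathcal H$, let $\gamma|_g$ be the coefficient of the Thom class in its restriction to this disc. It depends on the choices only by a sign. Restriction to the $T$-fixed part of the disc gives $\pm\omega_g\,\gamma|_g$.

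\subsection{Stable envelopes: definition}
Consider the quadratic form
\[
\tfrac12\ch_2(TX)+\sum_{i=1}^m(z_i-z_{i+1})c_1(V_i)
\]
in the Chern roots of the $V_i$, modulo terms without Chern roots. By self-duality it is integral. It defines a line bundle on the space of elliptic Chern roots and parameters. Let $\mathcal L$ be its pullback to the elliptic cohomology of $X$. Such square roots are also used in \cite{IMZ}.

Put $\mathcal M_g=\mathcal L|_g\otimes\Theta(-N_g^--U_g)$. Write $g\sim f$ if each $\det V_i$ has the same $A$-weight at $f$ and $g$.

\begin{proposition}\label{stab}
There is a unique meromorphic section $\Stab(f)$ of $\mathcal H\otimes\mathcal L\otimes\mathcal M_f^{-1}$, holomorphic along $E_A$, such that
\[
\Stab(f)|_f=\te(N_f^-),\qquad \Stab(f)|_g=0\quad(g\sim f,\ g\ne f).
\]
For any value of the variables of $T/A$ it is regular at generic $z$. It is supported on every closed union of attracting strata that contains the stratum of $f$.
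\end{proposition}

\begin{proof}
We follow \cite{O}. Filter $\Lambda$ by the \emph{height}, that is, the $\sigma$-weight of $\theta$ at the limit point. Since $\theta$ is ample, the steps are closed, and distinct strata of equal height are closed in their layer.

Hyperbolic restriction commutes with the vanishing cycles of an invariant function \cite{Br,Ri,De}. For a component $G$ of $(X^p)^A$ this says that pulling back to its attracting stratum and pushing forward identifies $H_T^*(G,\varphi_W)$ with the vanishing cohomology of $X^p$ with supports in that stratum. Restricting back to $G$ multiplies by the Euler class of the repelling bundle.

The critical scheme of $W$ on $(X^p)^A$ consists of the vector spaces $F_g^p$. So each $g$ contributes a free module of rank one. The connecting maps vanish generically by localization, hence everywhere. Thus $\mathcal H\otimes\mathcal L$ is filtered, and $\gamma\mapsto\gamma|_g/\te(N_g^-)$ identifies its graded pieces with the sums of the $\mathcal M_g$ of equal height.

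By self-duality, $\mathcal M_g\otimes\mathcal M_f^{-1}$ has degree zero along $E_A$. If $g\not\sim f$, it is nontrivial for generic $z$, so it has no cohomology. All $g\sim f$ lie in one layer. Therefore the prescribed section of that layer lifts uniquely. The same argument runs inside any closed union of strata.
\end{proof}

Put $S_{fg}=\Stab(f)|_g/\te(N_g^-)$. It is meromorphic in all variables and has a quadratic type. We write $\doteq$ for equality of matrices up to factors $\varepsilon(f)\varepsilon(g)$ with $\varepsilon=\pm1$.

\begin{lemma}\label{compare}\
\begin{enumerate}
\item Equivalent models have the same $S$, up to $\doteq$.
\item The matrix $S_{fg}\,\omega_g/\omega_f$ is the same for all $X^{p,k}$, up to $\doteq$.
\item For tie diagrams $f,g$ of $\DD$ we have $S^{\DD}_{fg}\doteq S^{\widetilde X}_{fg}\big|_{\nu=0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each part follows from uniqueness.

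(1) Choose a tubular neighborhood of $\psi^{-1}(0)$ with fiber coordinate $\psi$. After a smooth shift of $\lambda$, the function $\operatorname{Re}W$ is the sum of the reduced function and $\operatorname{Re}\langle\lambda,\psi\rangle$. The Thom isomorphism of the negative subbundle twists $\mathcal H$ by $\Theta(-U)$, while $\mathcal L$ changes by $\Theta(U)$. Both $\gamma|_g$ and $\te(N_g^-)$ are multiplied by $\pm\te$ of the part of $U|_g$ moved by $A$.

(2) Restrict to $X_\times=\{M=0\}$. This preserves the $T$-fixed locus and $N_g^-$, hence also $\omega_g\,\gamma|_g$.

(3) Restrict to the torus $\nu=0$ and to $\{\Phi=1\}$. The $\Phi$-axis in the component of $g$ is fixed by this torus and is transversal to the slice. Moving the disc along it shows that $\gamma|_g$ is unchanged. Now apply (1) and Proposition \ref{cross}.
\end{proof}

\subsection{Continuation in the number of D3 branes}
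For an adjacent pair of opposite parities, with D5 brane $\Ab_j$, put
\[
\Gamma_f(\nu)=\prod_{s=1}^{b_f}\te(\nu+s\eta_jh).
\]

\begin{theorem}\label{continue}
There is a matrix $\Sigma(a,z,h,\nu)$ of meromorphic functions of quadratic types, indexed by the tie diagrams of $\DD$, such that for all $K\ge\max_fb_f$
\[
S^{\DD}_{fg}\doteq\Sigma_{fg}\big|_{\nu=0},\qquad
S^{\DD_K}_{fg}\doteq\frac{\Gamma_f}{\Gamma_g}\,\Sigma_{fg}\Big|_{\nu=-(K+1)\eta_jh}.
\]
\end{theorem}

\begin{proof}
We may assume $\eta_j=1$. Let $\widetilde X$ and $\widetilde X'$ be the models attached to $\DD$ and $\DD_K$. They are built on the same $X_\times$, and $\nu+\nu'=-(K+1)h$. Let $\Sigma$ be the corresponding submatrix of $S^{\widetilde X}$.

By Proposition \ref{cross}(3), the Euler classes of the two components indexed by $f$ have the ratio
\[
\prod_{s=0}^{K-b_f}\te(\nu'+sh)\Big/\prod_{s=0}^{b_f}\te(\nu+sh).
\]
Up to sign and a factor independent of $f$, this is $\Gamma_f^{-2}$. The functions $\te(\chi)$, for $\chi$ distinct up to sign, are multiplicatively independent. So \eqref{omega} gives $\omega_f/\omega'_f=\pm\Gamma_f^{-1}$, up to a common factor. Now use Lemma \ref{compare}(2), and Lemma \ref{compare}(3) for both diagrams.
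\end{proof}

\section{Affine full flags}

Fix $N\ge1$. Let $\WW$ be the group of bijections $v$ of $\Z$ with $v(k+N)=v(k)+N$. It is generated by $\pi(k)=k+1$ and the simple reflections $s_i$. Take variables with $\alpha_{k+N}=\alpha_k+\hat t$ and $\mu_{k+N}=\mu_k+\hat\zeta$. Call $\mu$ \emph{regular} if the $\mu_k$ are distinct in $E$, and likewise $\alpha$. Throughout, $h$ is generic.

The \emph{roots} are the forms $\chi=\alpha_k-\alpha_l$ with $k\not\equiv l \pmod N$, with reflections $s_\chi$. Put
\[
\Inv(v)=\{\alpha_{v(k)}-\alpha_{v(l)}:k<l,\ v(k)>v(l)\},\qquad \ell(v)=|\Inv(v)| .
\]
For $1\le i\le N$ write $v(i)=j_i+k_iN$ with $1\le j_i\le N$, and define
\[
\beta_v=\sum_i\Big(\mu_i\alpha_{j_i}+k_i\mu_i\hat t-k_i\hat\zeta\alpha_{j_i}-\tbinom{k_i}2\hat\zeta\hat t\Big).
\]
Let $\WW_d$ consist of those $v$ with all $k_i\ge0$ and $\sum k_i=d$. If $v\in\WW_d$ and $\chi\in\Inv(v)$, then $s_\chi v\in\WW_d$.

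Put
\[
v^*(k)=N+1-v^{-1}(N+1-k),\qquad\alpha_k^*=\mu_{N+1-k},\qquad\mu_k^*=-\alpha_{N+1-k}.
\]
Then $*$ preserves $\WW_d$, and $\beta_{v^*}(\alpha^*,\mu^*)=-\beta_v(\alpha,\mu)$.

One computes $\beta_{v\pi}(\alpha,\mu\circ\pi)=\beta_v+\mu_{N+1}\hat t$. For $s=s_i$, the difference $\beta_{vs}(\alpha,\mu\circ s)-\beta_v$ is also independent of $v$, and
\begin{equation}\label{xy}
\beta_v-\beta_{vs}=xy,\qquad x=\alpha_{v(i)}-\alpha_{v(i+1)},\quad y=\mu_i-\mu_{i+1}.
\end{equation}
Both facts are clear for $0<i<N$, and follow for $i=0$ by conjugating with $\pi$.

Let $\kappa(x)=\te(h-x)/\te(x)$ and $\Delta_v=\prod_{\chi\in\Inv(v)}\kappa(\chi)$. Consider meromorphic functions $S_v(\alpha)$ of type $\beta_v-\beta_w$, with $S_w=1$. They form a \emph{solution} for $(w,\pm)$ if the functions $E_v=S_v\Delta_v^{\pm1}$ satisfy the respective condition below.
\begin{itemize}
\item[$(+)$] The family is finitely supported on $\WW$. Each $E_v/\prod_{\Inv(v)}\te(h-\chi)$ has only simple poles, where a root vanishes in $E$. For each root $\chi$, the sum $E_v+E_{s_\chi v}$ is regular along $\chi=0$.
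\item[$(-)$] The family is indexed by $\WW_d$. Each $E_v\prod_{\Inv(v)}\te(h-\chi)$ is holomorphic. For $\chi\in\Inv(v)$ we have $E_v=E_{s_\chi v}$ on $\chi=0$.
\end{itemize}

\begin{proposition}\label{flags}
For regular $\mu$ there are unique solutions $\mathsf S^\pm_{wv}$. They are holomorphic at regular $(\alpha,\mu)$, and for $v,w\in\WW_d$
\begin{equation}\label{flagmirror}
\mathsf S^-_{v^*w^*}(\alpha^*,\mu^*,-h)=(-1)^{\ell(v)+\ell(w)}\,\mathsf S^+_{wv}(\alpha,\mu,h).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Uniqueness.} Take $v$ in the support of the difference of two solutions, of maximal length for $(+)$ and of minimal length for $(-)$. By the conditions and quasi-periodicity, the difference of the two $S_v$ is holomorphic. The coefficient of $\alpha_j$ in its type is $\mu_{v^{-1}(j)}-\mu_{w^{-1}(j)}$. Since $v\ne w$, it is a section of a nontrivial line bundle of degree zero. So it vanishes.

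\emph{Existence for $(+)$.} With $x,y$ as in \eqref{xy}, define
\[
(\mathcal C_sE)_v(\mu)=\kappa(x)E_{vs}(\mu\circ s)+\lambda(x,y)E_v(\mu\circ s),\qquad\lambda(x,y)=\frac{\te(h)\te(x+y)}{\te(x)\te(y)} .
\]
This operator preserves $(+)$, for three reasons. The sets $\Inv(v)$ and $\Inv(vs)$ differ only by $\pm x$, and $\kappa(x)$ supplies the factor $\te(h-x)$. Along $x=0$ the function $\kappa(x)-\lambda(x,y)$ is regular, which gives both pole conditions there. Along any other root the coefficients are regular and agree for $v$ and $s_\chi v$.

Start with $E_v^{\pi^d}=\delta_{v,\pi^d}$, and put $E^{ws}=\mathcal C_sE^w$ when $\ell(ws)>\ell(w)$. By induction, $E^w$ is supported in lengths at most $\ell(w)$ and $E^w_w=\Delta_w$. The types are correct by \eqref{xy}, both in $\alpha$ and in $\mu$. So $E^w$ is the solution, and it is independent of the reduced word. Holomorphy of $\mathsf S^+$ at regular points follows from the recursion and $(+)$.

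\emph{Existence for $(-)$.} We check that \eqref{flagmirror} defines a solution. Its type and normalization are correct. Put
\[
\Delta^*_w=\Delta_{w^*}(\alpha^*,-h)=\prod_{k<l,\ w(k)>w(l)}\kappa(\mu_l-\mu_k),\qquad G^w=(-1)^{\ell(w)}E^w/\Delta_w^*,
\]
with pairs taken modulo translation by $N$. We must verify $(-)$ for the family $w^*\mapsto G_v^w/\Delta_v$, as functions of $\mu$.

Let $\mathcal R_s=\frac{\te(y)}{\te(h+y)}\mathcal C_s$. If $\ell(ws)>\ell(w)$, then $G^{ws}=\mathcal R_sG^w$. This gives the required bound on the poles in $\mu$. The identity $\te(x+y)\te(x-y)=\te(x)^2\te(y)^2(\wp(y)-\wp(x))$ implies
\[
\kappa(x)\kappa(-x)+\lambda(x,y)\lambda(x,-y)=\kappa(y)\kappa(-y).
\]
Together with $\lambda(-x,-y)=-\lambda(x,y)$, this gives $\mathcal R_s^2=1$. Hence $G^{ws}=\mathcal R_sG^w$ for all $w$.

At $y=0$ the operator $\mathcal R_s$ is the identity. So for a simple reflection $r$ we have $G^{wr}=G^w$ on the hyperplane of $r$, for all $w$. If this holds for a reflection $r$, then applying $\mathcal R_s$ to $G^{wsr}$ and $G^{ws}$ proves it for $srs$. It therefore holds for all reflections, which is the remaining condition.
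\end{proof}

\section{NS5 and D5 Resolutions}

In this section $\DD$ is \emph{separated}: the branes $\Zb_1,\dots,\Zb_m,\Ab_1,\dots,\Ab_n$ are consecutive. We assume that the dimension rises by $r_i>0$ at $\Zb_i$ and drops by $c_j>0$ at $\Ab_j$. A tie diagram is \emph{positive} if every tie has its NS5 brane on the left. We treat both the standard chamber ($\vs=1$) and its opposite ($\vs=-1$).

Let $N=\sum r_i=\sum c_j$. Divide $\Z$ periodically into consecutive \emph{rows} $\mathbf R_i$ of sizes $r_i$, and also into intervals $\mathbf C_j$ of sizes $c_j$, with $\mathbf R_1$ and $\mathbf C_1$ starting at $1$. Write $\langle k\rangle$ for $k$ minus the midpoint of its interval. For $1\le k\le N$ we will specialize
\begin{equation}\label{strings}
\begin{aligned}
\alpha_k&=a_j-\vs\eta_j\langle k\rangle h\quad(k\in\mathbf C_j),&\hat t&=t-\tfrac h2\textstyle\sum\epsilon_i,\\
\mu_k&=z_i+\epsilon_i\langle k\rangle h\quad(k\in\mathbf R_i),&\hat\zeta&=\zeta-\vs\tfrac h2\textstyle\sum\eta_j .
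\end{aligned}
\end{equation}
For generic $a,z,h$ these values are regular.

Let $f$ be positive. Cut $\mathbf R_i$ into cells of sizes $b_{ij}$, in order of decreasing $\vs j$. Cut $\mathbf C_j$ into cells of sizes $b_{ij}$, in order of increasing $\vs i$. Let $v_f,w_f\in\WW$ map each cell of a row onto the matching cell, with $\vs v_f$ increasing and $\vs w_f$ decreasing on cells.

\begin{theorem}\label{fusion}
For positive $f,g$, under the substitution \eqref{strings},
\[
\te(F_f)\,S_{fg}=\pm\te(h)^{(\dim F_f+\dim F_g)/2}\;\mathsf S^\vs_{w_fv_g}.
\]
The sign is a function of $f$ times a function of $g$.
\end{theorem}

\subsection{An open part of the model}
Let $V$ be the smallest space, of dimension $d$. The D5 branes identify the largest space with $\mathbb W=\C^{c_1}\oplus\dots\oplus\C^{c_n}\oplus V$. The composite of the maps $C$ gives an endomorphism $\mathsf T:\mathbb W\to V\subset\mathbb W$. Let $X^\circ\subset X(\DD)$ be the open set where each $C$ is onto and $\C^N$ generates $\mathbb W$ under $\mathsf T$. By the proof of Proposition \ref{fixed}, its $A$-fixed critical locus is the union of the positive $F_f$.

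The kernels of the partial composites form a flag $\ker\mathsf T=L_0\supset\dots\supset L_m=0$. Let $Q$ be the variety of such pairs $(\mathsf T,L_\bullet)$ modulo $GL(V)$. It is a flag bundle over the Quot scheme of length $d$ quotients of $\mathcal O^N_{\mathbb A^1}$. So it is smooth, and projective over the space of characteristic polynomials of $\mathsf T$.

Consider maps $\x\in\End\mathbb W$ that preserve the flag and vanish on $L_{i-1}/L_i$ for even $\Zb_i$. Let $\bar\x$ be the induced map on $\mathbb W/L_0\cong V$. Define $Y\to Q$ by requiring $\bar\x$ to equal the $\End V$ block of $\x$.

Count $V$ as block $n+1$. Let $\mathfrak g_j\subset\End\mathbb W$ consist of the blocks $(j,j')$ and $(j',j)$ with $j'\ge j$. Let $\mathsf n_j+H_j\subset\mathfrak g_j$ be the affine space of hook forms with $B=0$, where $\mathsf n_j$ is the Jordan block. Put
\[
X'=\Big\{(y,M):y\in Y,\ \ \x_j\in\mathsf n_j+H_j\text{ for even }\Ab_j,\ \ M\in\bigoplus_{\Ab_j\text{ odd}}(\mathsf n_j+H_j)\Big\},
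\]
with $W=-\tr M\x$. Here $\x_j$ is the component of $\x$ in $\mathfrak g_j$.

\begin{lemma}\label{open}
$Y$ is a vector bundle over $Q$, and $X'$ is a reduction of $X^\circ$. It is a model, and for positive $f,g$ it has the same $S_{fg}$ as $X(\DD)$, up to $\doteq$.
\end{lemma}

\begin{proof}
Since $C$ is onto, an even NS5 brane says that $\x^+$ kills $\ker C$ and induces $\x^-$. At an odd NS5 brane, $D$ is a multiplier for $C\x^+=\x^-C$. An even D5 brane says that $\x^-$ has hook form with corner $\x^+$. At an odd D5 brane, $B$ is a multiplier for the condition that the corner of $\x^-$ is $\x^+$. After eliminating the variables so determined, the equations of $X'$ remain.

We check their transversality. A dependence among them is a pair $\xi\in\End V$, $\y=\sum_{\rm even}\y_j$, with $\y_j\in\mathfrak g_j$ orthogonal to $H_j$, such that
\[
\tr(\y+\xi)\delta\x=\tr\xi\,\delta\bar\x
\]
for all variations. Conjugating the flag, $\x$ and the map $\mathbb W\to V$ by $GL(\mathbb W)$ gives $[\y+\xi,\x]=0$. Lemma \ref{lemhook}, applied for $j=1,2,\dots$ in turn, gives $\y=0$. Variations $\delta\x$ that vanish on $L_0$ then give $[\xi,\mathsf T]=0$. So $\xi=0$ by generation. This last step also shows that $Y$ is a vector bundle.

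By generation again, $Y$ embeds as a subbundle of $\bigoplus\mathfrak g_j$. The latter splits globally into attracting, neutral and repelling blocks. Hence a point of $Y$ or $X'$ has a limit exactly when its image in $Q$ has one and $\x,M$ have no repelling block. In $Q$ the condition is that $\mathsf T$ be nilpotent if $\vs=1$, and it is empty if $\vs=-1$. So the attracting sets are closed.

Let $\vs=1$, and take a critical point of $X^\circ$ with a limit in $X(\DD)$. Regular functions of negative weight vanish there. Among them are the coefficients of the characteristic polynomial of $\mathsf T$, and the repelling entries of $\x\mathsf T^k$ and $M\mathsf T^k$ from $\C^N$ to $\C^N$. By generation, the point has a limit in $X'$. Thus restriction to $X^\circ$ preserves the support condition.

Let $\vs=-1$. On the attracting set of $X'$, no vector $I$ has a component in $V$. Conversely, this closed condition passes to limits and forces a tie diagram to be positive. So the critical attracting set of $X'$ is closed in $X(\DD)$, and classes extend by zero. In both cases uniqueness finishes the proof.
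\end{proof}

List the bases of the $n$ blocks as $\mathsf e_1,\dots,\mathsf e_N$, each block forwards if $\vs=1$ and backwards if $\vs=-1$. Put $\mathsf e_{k+N}=\mathsf T\mathsf e_k$. The torus $\hat A$ with characters $\alpha_1,\dots,\alpha_N,\hat t$ acts on $Y$, and $T$ acts through the first line of \eqref{strings}. Use the \emph{refined chamber}, in which $\vs\alpha_k$ increases with $k$. The description of limits above applies to it as well. So $Y$, with $W=0$, is a model for $\hat A$.

The fixed points of $Q$ are the classes $[v]$ of $v\in\WW_d$ modulo permutations within rows. At $[v]$, the space $L_{i-1}/L_i$ is spanned by the $\mathsf e_{v(k)}$ with $k\in\mathbf R_i$. The tangent weights of $Q$ are
\begin{equation}\label{weights}
\chi_{kl}=\alpha_{v(k)}-\alpha_{v(l)},\qquad1\le l\le N,\quad v(k)\ge1,\quad k\text{ in an earlier row than }l .
\end{equation}
The fiber of $Y$ has the weights $h-\chi_{kl}$, for these pairs and for all $k,l$ in a common odd row.

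\subsection{NS5 fusion of stable envelopes}
Let $\rho(v)$ be the product of $\te(h-\epsilon_i\chi_{kl})/\te(\chi_{kl})$ over all $i$ and all $k<l$ in $\mathbf R_i$ with $\chi_{kl}$ repelling. Give $Y$ the K\"ahler variables $z_1,\dots,z_m$, with period $\zeta_Y=\hat\zeta+\vs Nh/2$.

\begin{proposition}\label{NS}
Let $\vs w$ be decreasing on rows, and let $\mu$ be as in \eqref{strings}. Then $\rho(v)\,S^Y_{[w][v]}=\mathsf S^\vs_{wv}$ for all $v\in\W W_d$.
\end{proposition}

\begin{proof}
Let $\hat Q$ and $\hat Y$ be the spaces attached to $N$ even rows of size one. Let $Z\subset\hat Y$ be the subbundle on which $\x$ vanishes on the even $L_{i-1}/L_i$. The map $Z\to Y$ is proper. Pull $\Stab([w])$ back to $Z$ and push it forward to $\hat Y$. The resulting class $\gamma$ is supported on the attracting set. By \eqref{weights},
\[
S_v:=\gamma|_v/\te(N_v^-)=\rho(v)\,S^Y_{[w][v]},\qquad S_w=1 .
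\]
We show that this is a solution for $(w,\vs)$.

\emph{Types.} Put $x_k=\alpha_{v(k)}$ and $\xi=c_1(V)|_v$, and work modulo terms independent of $v$ or of $\alpha$. Then
\[
\beta_v\equiv\sum\mu_kx_k-\hat\zeta\xi,\qquad\sum_{\Inv(v)}\chi\equiv N\xi-\sum kx_k,\qquad c_1(T_v\hat Q)\equiv N\xi-2\sum kx_k .
\]
The second formula is \eqref{xy} with $\mu_k=k$.

Compare the type of $\gamma|_v$ with $\frac12\ch_2(T_v\hat Y)$. Apart from the K\"ahler term, each pair $k<l$ in $\mathbf R_i$ contributes the difference $-\epsilon_ih\chi_{kl}/2$. This turns $z_i$ into $\mu_k$. Moreover,
\[
\tfrac12\ch_2(N_v^+-N_v^-)\equiv\vs\tfrac h2\Big(2\sum_{\Inv(v)}\chi-c_1(T_v\hat Q)\Big)\equiv\vs\tfrac{Nh}2\,\xi .
\]
So $S_v$ has type $\beta_v-\beta_w$.

\emph{Poles.} Restriction to the fiber over $v$ shows that $\gamma|_v$ is divisible by $\te$ of the repelling fiber weights. The roots in \eqref{weights} are pairwise non-proportional. Up to sign they are exactly those $\chi$ with $s_\chi v\in\WW_d$. The root $\chi=\chi_{kl}$ is tangent to the invariant line from $v$ to $s_\chi v$ obtained by adding multiples of $\mathsf e_{v(k)}$ to $\mathsf e_{v(l)}$. So on $\chi=0$ the restrictions of $\gamma$ at its two ends agree, and so do the other weights.

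For $\vs=-1$, the function $E_v$ is $\gamma|_v$ divided by $\te$ of all fiber weights, and $(-)$ follows. For $\vs=1$ we have $E_v=\gamma|_v/\te(T_v\hat Q)$. It remains to exclude poles coming from the weights that are multiples of $\hat t$. These weights are tangent to the fixed component $\prod\operatorname{Sym}^{k_i}\C$ of the diagonal torus of $GL_N$. On this component $\mathsf T$ is nilpotent only at $v$. So $\gamma|_v$ is divisible by its Euler class.
\end{proof}

\subsection{D5 fusion of stable envelopes}

\begin{proof}[Proof of Theorem \ref{fusion}]
\emph{Fixed points.} By the proof of Proposition \ref{fixed}, the point $f\in X'$ lies over $[v_f]=[w_f]$. In each block, the row of $e_s$ increases weakly with $s$. It repeats only when the row and the block have opposite parities.

Under $T$, the only zero weights of $Y$ belong to the entries $e_s\to e_{s+1}$ of $\x$ in even blocks and $e_{s+1}\to e_s$ in odd blocks. The former are fixed to be $1$ on $X'$. The latter are absent over $[v_f]$. The $H_j$ have no zero weights. So $f$ is isolated in $X'^T$, and the ordinary restriction of a class to $f$ is $\pm\omega_f\,\gamma|_f$.

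\emph{Construction.} Let $H=\bigoplus_{\rm odd}H_j$ and $\mathcal N=\bigoplus_{\rm even}\mathfrak g_j/H_j$, so that $TX'=TY+\mathcal K$ with $\mathcal K=H-\mathcal N$. Let $\psi$ be the section $(\x_j-\mathsf n_j)_j$ of $\mathcal N$. Its repelling part $\psi^-$ vanishes on the support of $\Stab^Y([v_f])$, and is transversal near $\{\psi=0\}$. By the Thom isomorphism, the class is there a pushforward from $\{\psi^-=0\}$ of a class with the same support.

Restrict the latter class to $\{\psi=0\}$. Pull it back to the locus $M\in\sum_{\rm odd}\mathsf n_j+H^+$, and push it forward to $X'$. Call the result $\gamma$. On its support $\x$ is triangular and $M$ is strictly triangular for the refined chamber. So the support lies in $\Lambda\cap W^{-1}(0)$.

Up to a constant twist, the line bundle of $\gamma$ is $\mathcal L_Y\otimes\Theta(\mathcal K^-)$. The blocks between $\C^{c_j}$ and $V$ contribute $\vs(\eta_j-c_j)h\,c_1(V)$ to $\ch_2(\mathcal K^+-\mathcal K^-)$, and the other blocks are constant. Since $\zeta_Y=\zeta+\vs\frac h2\sum(c_j-\eta_j)$, this bundle is $\mathcal L_{X'}$.

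Let $\mathsf c_g$ be $\te$ of those weights of $T_{[v_g]}Y$ that are trivial on $A$ and repelling for the refined chamber. The ordinary restriction of $\gamma$ to $g$ is a nonzero constant times
\[
\mathsf c_g\,\te(N_g^-)\,S^Y_{[v_f][v_g]} .
\]
Distinct tie diagrams lie over distinct components of $Q^A$. The strata over the component of $f$ and over components of smaller height form a closed set. So by Proposition \ref{stab} this restriction vanishes for $g\sim f$, $g\ne f$. We see below that $\mathsf c_f\ne0$. Hence $\gamma$ is a multiple of $\Stab(f)$, and Proposition \ref{NS} gives
\begin{equation}\label{almost}
S_{fg}\doteq\frac{\mathsf c_g/\omega_g}{\mathsf c_f/\omega_f}\cdot\frac{\mathsf S^\vs_{w_fv_g}}{\rho(v_g)} .
\end{equation}

\emph{Constants.} Take $e_s,e_{s+\delta}$ in block $j$, with $\delta>0$, and put $\chi=\eta_j\delta h$. In different rows they contribute the weights $\chi,\ h-\chi$ to $TY$. In a common odd row they contribute $h+\chi,\ h-\chi$. In both cases the first weight is the repelling one. In a common even row they contribute nothing.

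Let $p_\pm$ and $p'_\pm$ be the products of $\te(\delta h)$ and of $\te((\delta+1)h)$, respectively, over all pairs in a common row at $f$ with $\eta_j=\pm1$. Then
\[
\rho(v_f)=\pm\frac{p_+'p_-'}{p_+p_-},\qquad\te(F_f)=\pm\te(h)^{\dim F_f}\rho(v_f).
\]
Up to signs and factors independent of $f$, we also have
\[
\mathsf c_f=\frac{p'_+}{p_+p_-},\qquad\te(T_fX'^A)=\frac{p'_+}{p_+p_-p'_-}.
\]
In the same sense, \eqref{omega} now gives $\mathsf c_f/\omega_f=\te(h)^{\dim F_f/2}\rho(v_f)$. It also shows that the parity of $\dim F_f$ is constant. Substituting in \eqref{almost} proves the theorem.
\end{proof}

\section{3d Mirror Symmetry of Stable envelopes}

\subsection{Mirror Symmetry statement}
We use the standard chamber for both $\DD$ and $\DD^!$. Their variables are related by $a^!_i=z_i$, $z^!_j=a_j$ and $h^!=-h$; in particular $t$ and $\zeta$ are exchanged. By Proposition \ref{fixed}, the class $\te(F_f)$ is the same on both sides.

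\begin{theorem}\label{main}
For every brane diagram $\DD$ and all tie diagrams $f,g$,
\begin{equation}\label{mirror}
\te(F_f)\,S^{\DD}_{fg}(a,z,h)\doteq\te(F_g)\,S^{\DD^!}_{gf}(z,a,-h).
\end{equation}
\end{theorem}

Call a set of tie diagrams \emph{symmetric} if \eqref{mirror} holds for the submatrices it indexes. We first deduce the theorem from two lemmas.

\begin{lemma}\label{base}
In a separated diagram with all $r_i,c_j>0$, the positive tie diagrams form a symmetric set.
\end{lemma}

\begin{lemma}\label{step}
Fix an adjacent NS5--D5 pair in $\DD$ and a set of tie diagrams. The set is symmetric in either of the following cases.
\begin{enumerate}
\item The parities agree, and the set is symmetric in $\DD_1$.
\item The parities differ, and the set is symmetric in $\DD_K$ for all large $K$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
There are finitely many tie diagrams. Move D5 branes to the right across NS5 branes, one periodic pair at a time. Continue until the diagram is separated and every pair joined by a tie in some fixed point has its NS5 brane on the left. Then move all D5 branes through one further period.

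Use $K=1$ at crossings of equal parity, and any large $K$ at the others. A crossing changes only the ties of the crossed pair, which ends in the positive order. So all the original tie diagrams become positive. During the last period every brane acquires a tie, so all $r_i$ and $c_j$ are positive.

After renumbering the branes, Lemma \ref{base} applies to every diagram obtained in this way. Now apply Lemma \ref{step} to the crossings in reverse order.
\end{proof}

\subsection{Proofs of Lemma \ref{base} and Lemma \ref{step}}

\begin{proof}[Proof of Lemma \ref{base}]
Reflect $\DD^!$. This gives a separated diagram in which the same ties are positive. Its chamber is $\vs=-1$, and its variables are
\[
a'_{m+1-i}=z_i,\qquad z'_{n+1-j}=-a_j,\qquad h'=-h .
\]
For these data, \eqref{strings} gives exactly $(\alpha^*,\mu^*)$, including the two periods. From the order of the cells we get $w'_f=v_f^*$ and $v'_f=w_f^*$.

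Apply Theorem \ref{fusion} to both diagrams. By \eqref{flagmirror}, the two sides of \eqref{mirror} agree up to a sign $\varepsilon(f)\varepsilon'(g)$. Taking $f=g$ shows that $\varepsilon=\varepsilon'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
We have $(\DD_K)^!=(\DD^!)_K$. So (1) follows from Proposition \ref{HW} and Lemma \ref{compare}(1).

For (2), apply Theorem \ref{continue} to $\DD$ and $\DD^!$, obtaining $\Sigma$ and $\Sigma^!$. Both the parity of the D5 brane and the sign of $h$ are reversed in the mirror. So $\eta_jh$ and $\Gamma_f$ are the same for the two diagrams.

Let $\mathsf p_f$ be the factor of $\te(F_f)$ coming from all other pairs. In $\DD$ the Euler class of $F_f$ is $\mathsf p_f\Gamma_f(0)$. In $\DD_K$ it is
\[
\mathsf p_f\prod_{s=1}^{K-b_f}\te(s\eta_jh)=\pm\frac{\mathsf p_f}{\Gamma_f(\nu_K)}\prod_{s=1}^K\te(sh),\qquad\nu_K=-(K+1)\eta_jh .
\]
Hence \eqref{mirror} for $\DD_K$ says that
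\begin{equation}\label{family}
\mathsf p_f\,\Gamma_f\,\Sigma_{fg}\doteq\mathsf p_g\,\Gamma_g\,\Sigma^!_{gf}
\end{equation}
at $\nu=\nu_K$. One choice of signs occurs for infinitely many $K$.

Both sides of \eqref{family} are meromorphic sections of line bundles on the abelian variety of all the variables. The hyperplanes $\nu=\nu_K$ give infinitely many distinct divisors in it. If one side vanishes identically, then so does the other.

Otherwise their ratio, with that choice of signs, equals $1$ on infinitely many hyperplanes. Its quadratic type vanishes on these hyperplanes, so it is zero. The ratio is then a rational function equal to $1$ on infinitely many divisors. Thus \eqref{family} holds identically in $\nu$. Setting $\nu=0$ gives \eqref{mirror} for $\DD$.
\end{proof}

\begin{remark}
By Theorem \ref{main}, identity \eqref{family} holds for every adjacent pair of opposite parities. It is a mirror symmetry with one more continuous parameter.
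\end{remark}

\end{document}
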